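\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate{label=\rm(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator*{\Exp}{\mathbf{E}}
\DeclareMathOperator*{\Prob}{\mathbf{P}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\MI}{\mathrm{MI}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\zoo}{\{0,1\}}
\newcommand{\SYM}{\mathrm{SYM}}
\newcommand{\ROT}{\mathrm{ROT}}
\newcommand{\Fr}{\mathrm{F}}
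\renewcommand{\epsilon}{\varepsilon}

\title{An Extremal Separation of Randomized and Quantum\\ Communication Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two parties can evaluate any Boolean function of their $n$-bit inputs with $n+1$ bits of
communication, by having one party reveal its input. We prove that this trivial protocol can be
classically optimal, to within a factor of $1+o(1)$, for a function that has an exponentially
cheaper quantum protocol. Specifically, for every $r\le\sqrt n$ there is a \emph{total} Boolean
function with a two-message quantum protocol of cost $O(r\log^2n)$ and randomized communication
complexity $n-O(n/r)$. For partial functions, we obtain a separation of $O(\log^2n/\log\log n)$
versus $n-o(n)$. The classical lower bounds allow any number of rounds and any constant error below
$1/2$.

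Earlier separations for Boolean functions with polylogarithmic quantum cost reached $n^{1-o(1)}$ in
the partial case (Sherstov, Storozhenko, and Wu; Bansal and Sinha) and $n^{1-\epsilon}$ in the total
case (Le Gall). Our proofs use neither query complexity nor lifting. They rest on a condensation
theorem: if a problem is much harder than the correlation between its two inputs, then a random
submatrix of it is almost maximally hard.
\end{abstract}

\section{Introduction}

Communication complexity is one of the few settings in which exponential quantum advantage is a
theorem. Alice holds $x\in\zoo^n$, Bob holds $y\in\zoo^n$, and they wish to evaluate a Boolean
function $F(x,y)$ with a small probability of error. The function is \emph{total} if it is defined
on all pairs, and \emph{partial} otherwise. We write $R_\epsilon(F)$ for the least number of bits
exchanged by a randomized protocol with error $\epsilon$, and $Q_\epsilon(F)$ for the least number
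of qubits exchanged by a quantum protocol. Two general bounds limit the gap between these
quantities:
\begin{equation}\label{eq:limits}
R_{1/3}(F)\le n+1,\qquad\qquad R_{1/3}(F)\le 2^{O(Q_{1/3}(F)+1)}.
\end{equation}
The first is achieved by the trivial protocol, in which Alice sends $x$ and Bob announces the
answer. The second is due to Kremer~\cite{Kre95}. This paper asks how close a function with an
efficient quantum protocol can come to the first bound.

\subsection{The size of the quantum advantage}

Raz~\cite{Raz99} gave the first exponential bounded-error separation for a partial function, and
Klartag and Regev~\cite{KR11} obtained one with a single quantum message. In both cases the
classical lower bound is a small power of the input length. Sherstov, Storozhenko, and
Wu~\cite{SSW23} and, independently, Bansal and Sinha~\cite{BS21} raised it to $\Omega(n^{1-\epsilon})$
for any constant $\epsilon>0$, at quantum cost $O(\log n)$. They did so by settling the
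corresponding question for query complexity~\cite{AA18} and applying a lifting
theorem~\cite{CFKMP19}. With polylogarithmic quantum cost, their lower bound becomes
$n^{1-\Theta(1/\log\log n)}$.

For total functions, only polynomial gaps were known until this year, when Gavinsky~\cite{Gav26}
separated polylogarithmic quantum cost from randomized cost $\tilde\Omega(n^{1/6})$. Le
Gall~\cite{LeG26} improved the exponent to $1-\epsilon$ for every constant $\epsilon>0$.

For tasks with many acceptable outputs, the largest gap is known up to constant factors, both for
sampling~\cite{Mon19} and for search~\cite{ADGG26}. For Boolean functions, the results above leave
open a basic possibility: that an efficient quantum protocol always gives the classical parties
\emph{some} advantage over sending the whole input, if only a factor of two. We rule this out.

\subsection{Our results: total functions}

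Our first result shows that the classical parties may be unable to save any constant fraction of
the input.

\begin{theorem}\label{thm:MAIN-total}
Fix $\epsilon\in(0,1/2)$. For all large enough $n$ and every integer $r$ with $32\le r\le\sqrt n$,
there is a function $F\colon\zoo^n\times\zoo^n\to\zoo$ with
\begin{align*}
Q_{1/3}(F)&=O(r\log^2n),\\
R_{\epsilon}(F)&\ge n-O(n/r).
\end{align*}
The quantum protocol has two messages and uses no prior entanglement.
\end{theorem}

\noindent Letting $r$ grow slowly gives the following statement, in which the classical bound is
optimal including its leading constant.

\begin{corollary}\label{cor:MAIN-total}
Fix $\epsilon\in(0,1/2)$, and let $r(n)\to\infty$. Then there is a total Boolean function $F$ on
$\zoo^n\times\zoo^n$ with $Q_{1/3}(F)=O(r(n)\log^2n)$ and $R_\epsilon(F)=(1-o(1))\,n$.
\end{corollary}

\subsection{Our results: partial functions}

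A different construction reaches the same classical bound with fewer qubits.

\begin{theorem}\label{thm:MAIN-partial}
Fix $\epsilon\in(0,1/2)$ and $\zeta\in(0,1)$. For all large enough $n$, there is a partial Boolean
function $F$ on $\zoo^n\times\zoo^n$ with
\begin{align*}
Q_{1/3}(F)&=O\!\left(\frac{\log^2n}{\log\log n}\right),\\
R_{\epsilon}(F)&\ge n-O\!\left(\frac{n}{(\log n)^{1-\zeta}}\right).
\end{align*}
\end{theorem}

\noindent The same construction covers all smaller quantum costs, down to $O(\log n)$.

\begin{theorem}\label{thm:MAIN-tradeoff}
For all large enough $n$ and every integer $k\ge6$, there is a partial Boolean function $F$ on
$\zoo^n\times\zoo^n$ with $Q_{1/3}(F)\le2k\lceil\log n\rceil$ and
$R_{1/3}(F)=\Omega(n^{1-2/k})$. The implied constant is absolute.
\end{theorem}

\noindent For constant $k$, this recovers the communication separation of~\cite{SSW23,BS21}. The
difference is that the quantum cost is linear in $k$ here, and exponential in $k$ there.

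\subsection{Our results: condensation}

All three theorems are derived from a general principle. Suppose that independent inputs are almost
always a $0$-input, that $1$-inputs can be planted by introducing $I$ bits of correlation, and that
no rectangle specified by $H$ bits can avoid the planted inputs. Formally:

\begin{definition}\label{def:planting}
Let $F\colon\Xcal\times\Ycal\to\{0,1,*\}$ be given, where $\Xcal$ and $\Ycal$ are probability
spaces, and let $x\in\Xcal$ and $y\in\Ycal$ be drawn independently. An \emph{$(I,H,\delta)$-planting}
for $F$ is a function $\rho\colon\Xcal\times\Ycal\to[0,2^I]$, where $I\geq0$, such that:
\begin{enumerate}
\item $\rho$ vanishes outside $F^{-1}(1)$, and $\Prob[F(x,y)\ne0]\le\delta$;
\item $\Exp\rho(x,y)\le1+\delta$;
\item $\Exp[f(x)g(y)\rho(x,y)]\ge1-\delta$ for all probability densities $f,g$ bounded by $2^H$.
\end{enumerate}
\end{definition}

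\begin{theorem}\label{thm:MAIN-condensation}
Let $0<\eta\le1/4$, and suppose that $F$ has an $(I,H,\eta^2/16)$-planting. Then for every $n\ge1$
there are maps $\xi\colon\zoo^n\to\Xcal$ and $\upsilon\colon\zoo^n\to\Ycal$ such that the function
$F'(i,j)=F(\xi(i),\upsilon(j))$ satisfies
\[
R_{\frac12-2\eta}(F')\ \ge\ \min\left\{\frac{\eta H}{128},\ n-2I-\log n\right\}-3\log\frac1\eta-6.
\]
\end{theorem}

\noindent Every protocol for $F$ gives one of the same cost for $F'$, and $F'$ is total whenever $F$
is. The original input length plays no role, and may be infinite. To obtain a lower bound of
$n-o(n)$, it thus suffices to find a quantumly easy problem with $H/I\to\infty$.

\subsection{Limitations of previous analyses}

The separations of~\cite{SSW23,BS21} come from $k$-fold forrelation and its variants. The classical
lower bound is $n^{1-1/k}$ up to logarithmic factors, and the quantum algorithm has advantage
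$2^{-\Theta(k)}$. Bringing $n^{1-1/k}$ within a polylogarithmic factor of $n$ requires
$k=\Omega(\log n/\log\log n)$, at which point error reduction costs far more than polylogarithmically
many qubits. The conversion to total functions in~\cite{LeG26} appends a certificate to the input and
loses further logarithmic factors.

Even a linear query lower bound would not give our results by this route, because lifting theorems
are only accurate up to a constant factor. Theorem~\ref{thm:MAIN-condensation} makes such losses
harmless. They affect only the size of the submatrix that we select, and the leading term of the
final bound is always $n$.

\subsection{Our approach}

\subsubsection*{Condensation}
We choose $2^n$ rows and $2^n$ columns at random, and show that \emph{every} $L\times L$ submatrix
with $L\approx4^In$ contains its fair share of planted inputs. There are about $2^{2nL}$ such
submatrices, so each must fail with correspondingly small probability. If the failure probability
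were larger, conditioning on failure would disturb each row and column by only $O(n)$ bits. After
some rows and columns are revealed, a further row and a further column would also be almost
independent. Their marginals would then violate Definition~\ref{def:planting}(iii). This argument is
given in Section~\ref{sec:condensation}.

\subsubsection*{A total function with a hidden symmetry}
Alice and Bob hold homogeneous bivariate polynomials $A_1,\dots,A_r$ and $B_1,\dots,B_r$ of degree
$k$ over a large finite field. They must decide whether $P=\sum A_iB_i$ is invariant under some
reflection of the plane. A polynomial of low degree is either exactly invariant or far from it, so
no promise is needed, and a quantum protocol finds the reflection from logarithmically many
evaluations of $P$ in superposition. Planting a symmetry imposes $k$ linear constraints on $P$,
whatever the value of $r$. On the other hand, we prove that a rectangle can only control $P$ at the
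zeros of a fixed polynomial, at a price of $\Omega(r)$ field elements per zero, and that a random
reflection maps none of these zeros to another. Hence $H/I=\Omega(r)$. The details are in
Section~\ref{sec:symmetry}.

\subsubsection*{Interleaved rotations}
Alice and Bob each hold $k$ orthogonal matrices of order $d$, and must decide whether their
interleaved product nearly fixes a given direction. The quantum protocol passes a single vector back
and forth. Its advantage does not decay with $k$, and planting costs only $I=O(d)$ bits, again for
any $k$. We prove that $H=\Omega(kd^{1-2/k})$. The main step is a bound on the Fourier coefficients
of a bounded density on $\mathrm O(d)^k$ at the spherical harmonic representations, which remains
effective for degrees up to a constant multiple of $d$. It appears in Section~\ref{sec:rotations}.
Section~\ref{sec:main} then sets the parameters.

\subsection{Related work and future directions}

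The problem of Section~\ref{sec:symmetry} is a distributed relative of Simon's
problem~\cite{Sim97}, and its protocol uses the sequential test of Ettinger, H{\o}yer, and
Knill~\cite{EHK04}. Anselm et al.~\cite{ADGG26} pair low-degree polynomials with shifts to obtain
one-way separations for search problems, and Chattopadhyay, Garg, and Sherif~\cite{CGS21} proposed
unions of subspaces as hard functions of small approximate rank. Lemma~\ref{lem:regular} adapts the
density-restoring partition of~\cite{GPW20} from sets of coordinates to polynomial moduli.

Interleaved products were studied by Gowers and Viola~\cite{GV19} over finite groups. Arunachalam,
Girish, and Lifshitz~\cite{AGL23} used a product of four unitaries, analyzed by nonabelian Fourier
methods, for a quantum-classical separation. The use of spherical harmonics in this area goes back
to~\cite{KR11}, and the idea of importing hypercontractivity into a compact group through a coupling
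with Gaussian matrices is due to Ellis, Kindler, Lifshitz, and Minzer~\cite{EKLM24}. Hardness
condensation by passing to submatrices is studied in~\cite{GNRS24}, and hard distributions with
limited correlation in~\cite{BGK15}. The conditioning step in Lemma~\ref{lem:deviation} is the
familiar one from correlation rounding~\cite{RT12}.

Our results are optimal on the classical side only. By~\eqref{eq:limits}, linear randomized
complexity requires $\Omega(\log n)$ qubits, and we have not been able to decide whether $O(\log n)$
qubits suffice for a Boolean function. In addition, our functions are random submatrices of explicit
matrices, and we do not know an explicit example with $R_{1/3}(F)=n-o(n)$. Finally,
Theorem~\ref{thm:MAIN-total} leaves a classical saving of $n/\mathrm{polylog}(n)$ bits unexcluded at
polylogarithmic quantum cost. It would be interesting to know whether such a saving is always
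available.

\section{Preliminaries}

\subsection{General notation}

Logarithms are to base $2$. All probability spaces are finite or compact metric spaces, and all
functions are measurable. A \emph{density} is a nonnegative function with expectation $1$, and
$\|f\|_p=(\Exp|f|^p)^{1/p}$. Finite sets carry the uniform distribution. The orthogonal group
$\mathrm O(d)$ and the sphere $S^{d-1}$ carry their invariant probability measures. For matrices and
tensors, $\|\cdot\|_\Fr$ is the Euclidean norm of the entries.

\subsection{Communication}

A partial Boolean function has values in $\{0,1,*\}$, and a protocol may behave arbitrarily on
inputs with value $*$. A deterministic protocol of cost $c$ partitions the input space into at most
$2^c$ rectangles, each labeled with an output. A randomized protocol is a distribution on
deterministic ones, so that coins are public. Quantum protocols have no prior entanglement, and the
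recipient of the last message produces the output. Local computation is unrestricted throughout.

\subsection{Information theory}

We write $\KL(\cdot\,\|\,\cdot)$ for relative entropy and $\MI(\cdot\,;\cdot)$ for mutual
information, both in bits. For a density $f$, put $\KL(f)=\Exp[f\log f]$. We use the chain rules for
these quantities, and Pinsker's inequality in the weak form that total variation distance is at most
the square root of relative entropy~\cite{CT06}. We also use the fact that $\MI(X;Y)$ is at most the
relative entropy of the law of $(X,Y)$ with respect to any product distribution. Since
$t\log t\ge-1$ for $t\ge0$, every density satisfies
\begin{equation}\label{eq:truncate}
\Exp\bigl[f\cdot\mathbf 1_{f>2^s}\bigr]\le\frac{\KL(f)+1}{s},\qquad s>0.
\end{equation}

\subsection{Analytic facts}

The first fact is Lindsey's lemma.

\begin{fact}\label{fact:lindsey}
Let $q$ be a prime, $\omega=e^{2\pi\mathrm i/q}$, and let $\beta$ be a bilinear form of rank $t$ on a
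product of two finite $\FF_q$-vector spaces. Then for all complex functions $f,g$ on these spaces,
\[
\left|\Exp_{a,b}f(a)g(b)\,\omega^{\beta(a,b)}\right|\le q^{-t/2}\|f\|_2\|g\|_2.
\]
\end{fact}

\begin{proof}
Averaging $f$ and $g$ over the cosets of the two kernels of $\beta$ preserves the left-hand side and
does not increase the norms. We may therefore assume that $\beta$ is nondegenerate. The matrix
$q^{-t/2}[\omega^{\beta(a,b)}]$ is then unitary.
\end{proof}

The second is Gaussian hypercontractivity; see~\cite[Chapters 9 and 11]{ODo14}.

\begin{fact}\label{fact:hyper}
If $\Psi$ is a real polynomial of degree at most $m$ in independent standard Gaussians, then
$\|\Psi\|_p\le(p-1)^{m/2}\|\Psi\|_2$ for all $p\ge2$.
\end{fact}

\subsection{Spherical harmonics}\label{sec:harmonics}

The following material is classical~\cite{SW71,Vil68}. Let $d\ge3$. Then $L^2(S^{d-1})$ is the
orthogonal sum of the spaces $\Hcal_\ell$ of spherical harmonics of degree $\ell=0,1,2,\dots$. The
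group $\mathrm O(d)$ acts on $\Hcal_\ell$ by an orthogonal representation $\pi_\ell$ that is
irreducible over $\mathbb C$. As a representation, $\Hcal_\ell$ is isometric to the space of
symmetric traceless tensors in $(\RR^d)^{\otimes\ell}$, with $U$ acting as $U^{\otimes\ell}$. Its
dimension $N_\ell=\binom{d+\ell-1}{\ell}-\binom{d+\ell-3}{\ell-2}$ obeys
\begin{equation}\label{eq:dimension}
d+\ell-2\le\binom{d+\ell-2}{\ell}\le N_\ell\le d^\ell,\qquad\ell\ge1.
\end{equation}
By Schur orthogonality, the matrix entries of $\sqrt{N_\ell}\,\pi_\ell$ in an orthonormal basis are
orthonormal functions on $\mathrm O(d)$. Finally, the squares of the members of an orthonormal basis
of $\Hcal_\ell$ sum to $N_\ell$ at every point of the sphere. Hence the projection $\phi_\ell$ of a
bounded density $\phi$ onto $\Hcal_\ell$ satisfies
\begin{equation}\label{eq:projection}
\|\phi_\ell\|_2^2\le N_\ell .
\end{equation}

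\section{Condensation}\label{sec:condensation}

In this section we prove Theorem~\ref{thm:MAIN-condensation}. Throughout, $0<\eta\le1/4$,
$\delta=\eta^2/16$, and $\rho$ is an $(I,H,\delta)$-planting for $F$.

\subsection{A large deviation bound}

We first show that a small random submatrix is extremely unlikely to be short of planted inputs.

\begin{lemma}\label{lem:deviation}
Let $1\le\kappa\le\eta H/64$, and let $L\ge4^{I+1}\kappa/\eta^2$ be an integer. Draw
$X_1,\dots,X_L\in\Xcal$ and $Y_1,\dots,Y_L\in\Ycal$ independently. Then
\[
\Prob\left[\frac1{L^2}\sum_{i,j=1}^L\rho(X_i,Y_j)<1-\eta\right]<2^{-\kappa L}.
\]
\end{lemma}

\begin{proof}
Suppose that the event has probability at least $2^{-\kappa L}$, and condition on it for the rest of
the proof. The joint law of $X=(X_1,\dots,X_L)$ and $Y=(Y_1,\dots,Y_L)$ then has relative entropy at
most $\kappa L$ with respect to the original product distribution. In particular,
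$\MI(X;Y)\le\kappa L$.

Choose $i,j\in\{1,\dots,L\}$ uniformly and independently of everything else. By the choice of the
event,
\begin{equation}\label{eq:deficit}
\Exp\rho(X_i,Y_j)<1-\eta.
\end{equation}
Put $Z=(i,j,X_{<i},Y_{<j})$. Let $f_Z$ and $g_Z$ be the conditional densities of $X_i$ and of $Y_j$
given $Z$. Applying the chain rule to both arguments of $\MI(X;Y)$ gives
\begin{equation}\label{eq:small-MI}
\MI(X_i;Y_j\mid Z)=\frac{\MI(X;Y)}{L^2}\le\frac\kappa L.
\end{equation}
For each fixed $j$, the sum over $i$ of the expected values of $\KL(f_Z)$ is the conditional relative
entropy of $X$ given $Y_{<j}$, which is at most $\kappa L$. The same holds with $X$ and $Y$
interchanged. Therefore
\begin{equation}\label{eq:small-KL}
\Exp\KL(f_Z)\le\kappa,\qquad\Exp\KL(g_Z)\le\kappa.
\end{equation}

For a density $f$, let $t(f)=\Exp[f\cdot\mathbf1_{f>2^{H-1}}]$. We claim that all densities $f,g$
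satisfy
\begin{equation}\label{eq:unbounded}
\Exp_{x,y}[f(x)g(y)\rho(x,y)]\ge1-\delta-2t(f)-2t(g).
\end{equation}
If $t(f)$ or $t(g)$ exceeds $1/2$, the right-hand side is negative. Otherwise, discard the values of
$f$ and $g$ above $2^{H-1}$ and renormalize. The resulting densities are bounded by $2^H$, so
$\rho\ge0$ and Definition~\ref{def:planting}(iii) bound the left-hand side from below by
$(1-t(f))(1-t(g))(1-\delta)$. This proves~\eqref{eq:unbounded}.

By~\eqref{eq:truncate} and~\eqref{eq:small-KL}, both $t(f_Z)$ and $t(g_Z)$ have expectation at most
$(\kappa+1)/(H-1)\le4\kappa/H$. Hence
\begin{align*}
\Exp\rho(X_i,Y_j)
&\ge\Exp_Z\Exp_{x,y}[f_Z(x)g_Z(y)\rho(x,y)]-2^I\sqrt{\kappa/L}\\
&\ge1-\delta-\frac{16\kappa}{H}-2^I\sqrt{\kappa/L}\\
&\ge1-\frac\eta4-\frac\eta4-\frac\eta2.
\end{align*}
Here the first step combines~\eqref{eq:small-MI} with the inequalities of Pinsker and Jensen and the
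bound $0\le\rho\le2^I$; the second is~\eqref{eq:unbounded}; and the third uses the hypotheses on
$\kappa$ and $L$. This contradicts~\eqref{eq:deficit}.
\end{proof}

\subsection{Selecting the submatrix}

\begin{proof}[Proof of Theorem~\ref{thm:MAIN-condensation}]
Put
\[
h=\left\lfloor\min\left\{\frac{\eta H}{128},\ n-2I-\log n\right\}-2\log\frac1\eta-5\right\rfloor.
\]
It suffices to prove a lower bound of $h-\log(1/\eta)$, and we may assume that $h\ge1$. Set $N=2^n$,
$L=2^{n-h}$, and $\kappa=2h+4$. Then $\kappa\le\eta H/64$. Also $\kappa\le6n$, whence
$L\ge32n\,4^I/\eta^2\ge4^{I+1}\kappa/\eta^2$. Thus Lemma~\ref{lem:deviation} applies.

Choose all values of $\xi$ and $\upsilon$ independently at random, and put
$\rho'(i,j)=\rho(\xi(i),\upsilon(j))$. Consider the following three properties:
\begin{enumerate}[label=(\alph*)]
\item $\rho'$ has average at least $1-\eta$ on every $L\times L$ rectangle;
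\item $F'=0$ on all but at most an $\eta$ fraction of the inputs;
\item $\rho'$ has average at most $1+\eta$ overall.
\end{enumerate}
The number of $L\times L$ rectangles is at most $(eN/L)^{2L}\le2^{(2h+3)L}$. By
Lemma~\ref{lem:deviation}, property~(a) fails with probability at most $2^{-L}\le1/L\le\eta/16$. By
Markov's inequality, (b) fails with probability at most $\delta/\eta=\eta/16$, and (c) with
probability at most $(1+\delta)/(1+\eta)\le1-\eta/2+\eta/16$. These three bounds sum to less than
$1$. Fix $\xi$ and $\upsilon$ that have all three properties. By averaging, (a) extends to every
rectangle whose sides both have size at least $L$.

Consider a deterministic protocol of cost $c$, and let $S$ be the set of inputs on which it outputs
$0$. A rectangle with a side smaller than $L$ contains less than a $2^{-h}$ fraction of the inputs.
Discarding such rectangles and applying~(a) to the others, we obtain
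\begin{equation}\label{eq:corruption}
\frac1{N^2}\sum_{(i,j)\in S}\rho'(i,j)\ge(1-\eta)\frac{|S|}{N^2}-2^{c-h}.
\end{equation}
Now take a randomized protocol for $F'$ with cost $c$ and error $\epsilon=\frac12-2\eta$, and
average~\eqref{eq:corruption} over its coins. Since $\rho'$ is supported on $1$-inputs, (c) shows that
the left-hand side has expectation at most $\epsilon(1+\eta)$. By~(b), the expectation of $|S|/N^2$ is
at least $(1-\epsilon)(1-\eta)$. Consequently
\[
2^{c-h}\ge(1-\eta)^2(1-\epsilon)-\epsilon(1+\eta)\ge1-2\epsilon-3\eta=\eta,
\]
and $c\ge h-\log(1/\eta)$.
\end{proof}

\section{A total function with a hidden symmetry}\label{sec:symmetry}

Fix integers $k\ge3$ and $r\ge32$, and a prime $q>4k$. A \emph{form} is a homogeneous polynomial in
two variables over $\FF_q$. Let $V_j$ be the space of forms of degree $j$, so that $\dim V_j=j+1$,
and put $V_{-1}=\{0\}$. A \emph{reflection} is a matrix
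\[
\sigma=\begin{pmatrix}a&b\\c&-a\end{pmatrix}\in\FF_q^{2\times2},\qquad a^2+bc=1.
\]
There are $q^2+q$ reflections. Each has eigenvalues $1$ and $-1$, and is its own inverse.

Alice's input is $A=(A_1,\dots,A_r)\in V_k^r$, and Bob's input is $B=(B_1,\dots,B_r)\in V_k^r$. Put
\[
P_{A,B}=A_1B_1+\dots+A_rB_r\in V_{2k}.
\]
We study the total function
\[
\SYM_{q,k,r}(A,B)=\begin{cases}1&\text{if }P_{A,B}\circ\sigma=P_{A,B}\text{ for some reflection }\sigma,\\
0&\text{otherwise.}\end{cases}
\]
Section~\ref{sec:sym-protocol} gives the quantum protocol. Sections~\ref{sec:sym-forms}
and~\ref{sec:sym-regular} prepare for the construction of a planting in
Section~\ref{sec:sym-planting}.

\subsection{The quantum protocol}\label{sec:sym-protocol}

\begin{proposition}\label{prop:sym-protocol}
The function $\SYM_{q,k,r}$ has a two-message quantum protocol with error at most $1/3$ and cost
$O(r\log^2q)$.
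\end{proposition}

\begin{proof}
Write $P=P_{A,B}$. Alice sends $q^{-1}\sum_{z\in\FF_q^2}|z\rangle|A_1(z),\dots,A_r(z)\rangle$. Bob
computes $P(z)$ into a new register and returns all registers. Alice erases the values $A_i(z)$,
which leaves her with
\[
|\psi\rangle=\frac1q\sum_{z\in\FF_q^2}|z\rangle|P(z)\rangle.
\]
This costs $O(r\log q)$ qubits. The parties do it $m=O(\log q)$ times in parallel, where $m$ is
chosen so that $(q^2+q)(3/4)^{m/2}\le1/10$. Let $|\Psi\rangle=|\psi\rangle^{\otimes m}$.

For a reflection $\sigma$, let $T_\sigma$ be the unitary involution
$|z\rangle|t\rangle\mapsto|\sigma z\rangle|t\rangle$, and consider the projector
$\Pi_\sigma=((1+T_\sigma)/2)^{\otimes m}$. We have
$\langle\psi|T_\sigma|\psi\rangle=\Prob_z[P(\sigma z)=P(z)]$. If $P\circ\sigma=P$, then
$\Pi_\sigma|\Psi\rangle=|\Psi\rangle$. Otherwise this probability is at most $2k/q\le1/2$ by the
Schwartz--Zippel lemma, and $\|\Pi_\sigma|\Psi\rangle\|\le(3/4)^{m/2}$.

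Alice performs the measurements $\{\Pi_\sigma,1-\Pi_\sigma\}$ in a fixed order
$\sigma_1,\sigma_2,\dots$, and outputs $1$ if the first outcome ever occurs. If none of
$\sigma_1,\dots,\sigma_j$ fixes $P$, then telescoping gives
\begin{equation}\label{eq:telescope}
\bigl\|(1-\Pi_{\sigma_j})\cdots(1-\Pi_{\sigma_1})|\Psi\rangle-|\Psi\rangle\bigr\|
\le\sum_{i\le j}\|\Pi_{\sigma_i}|\Psi\rangle\|\le\frac1{10}.
\end{equation}
On a $0$-input, Alice therefore outputs $0$ with probability at least $0.81$. On a $1$-input, let
$\sigma_{j+1}$ be the first reflection that fixes $P$. Since $1-\Pi_{\sigma_{j+1}}$ annihilates
$|\Psi\rangle$, inequality~\eqref{eq:telescope} shows that she outputs $0$ with probability at most
$0.01$.
\end{proof}

\subsection{Functionals on forms}\label{sec:sym-forms}

Let $\lambda$ be a nonzero linear functional on $V_{2k}$. We say that a form $G\in V_j$, where
$j\le2k$, \emph{annihilates} $\lambda$ if $\lambda$ vanishes on $G\cdot V_{2k-j}$. The \emph{order} of
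$\lambda$ is the least degree of a nonzero annihilating form. The order is at least $1$. It is at
most $k+1$, because $\dim V_{k+1}>\dim V_{k-1}$. The next lemma is part of Sylvester's classical
theory of binary forms.

\begin{lemma}\label{lem:apolar}
Let $\lambda$ have order $s$, with annihilating form $D\ne0$ of degree $s$. Then $D$ divides every
annihilating form of degree at most $2k+1-s$. Moreover, at most $q^{3s}$ functionals have order $s$.
\end{lemma}

\begin{proof}
Let $G\ne0$ be an annihilating form of degree $j\le2k+1-s$. Write $D=CD'$ and $G=CG'$ with $D',G'$
coprime, of degrees $s',j'$, and put $m=2k-\deg C$. Then $m\ge s'+j'-1$. The subspaces $D'V_{m-s'}$
and $G'V_{m-j'}$ of $V_m$ intersect in $D'G'V_{m-s'-j'}$. Their sum thus has dimension
\[
(m-s'+1)+(m-j'+1)-(m-s'-j'+1)=m+1,
\]
and equals $V_m$. It follows that $C$ annihilates $\lambda$. By minimality, $\deg C=s$, so that $D$
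divides $G$.

For the count, there are at most $q^{s+1}$ choices of $D$, and $DV_{2k-s}$ has codimension $s$ in
$V_{2k}$. This gives at most $q^{2s+1}\le q^{3s}$ functionals.
\end{proof}

We also need to know that a random reflection moves the zeros of a given form off themselves.

\begin{lemma}\label{lem:coprime}
Let $C\ne0$ be a form of degree $m$. For a uniformly random reflection $\sigma$, the forms $C$ and
$C\circ\sigma$ are coprime with probability at least $1-2m^2/q$.
\end{lemma}

\begin{proof}
Over the algebraic closure of $\FF_q$, the form $C$ vanishes on at most $m$ lines through the origin.
If $C$ and $C\circ\sigma$ have a common factor, then $\sigma$ maps one of these lines to one of these
lines. Fix an ordered pair of lines, spanned by $z$ and $z'$. The vector $\sigma z$ is parallel to
$z'$ precisely when
\[
a(z_1z_2'+z_2z_1')+b\,z_2z_2'-c\,z_1z_1'=0.
\]
Up to sign, the three coefficients are those of the nonzero polynomial $(z_1t+z_2)(z_1't+z_2')$. The
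solutions $(a,b,c)\in\FF_q^3$ therefore form a proper subspace. It contains at most $q+1$ lines
through the origin, and each of them has at most two points with $a^2+bc=1$. Each of the at most
$m^2$ pairs thus accounts for at most a $2/q$ fraction of the reflections.
\end{proof}

\subsection{Regular distributions}\label{sec:sym-regular}

For a nonzero form $C$ of degree $u\le k+1$, a \emph{class modulo $C$} is a coset of $(CV_{k-u})^r$
in $V_k^r$. There are $q^{ru}$ classes. We call a distribution on $V_k^r$ \emph{$C$-regular} if it is
supported on a single class modulo $C$, and if for every nonzero form $G$ of degree at most $k+1-u$,
each class modulo $CG$ has probability at most $q^{-(15/16)r\deg G}$. The uniform distribution is
$1$-regular.

\begin{lemma}\label{lem:regular}
Let $f$ be a density on $V_k^r$ bounded by $q^{rk/128-1}$. Then, apart from a portion of mass at most
$1/q$, the distribution $f$ is a mixture of distributions each of which is $C$-regular for some $C$
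of degree at most $k/8$.
\end{lemma}

\begin{proof}
We remove pieces from $f$ for as long as the remaining mass exceeds $1/q$. Normalize the remainder to
a distribution $\mu$, whose density is at most $q^{rk/128}$. Choose a nonzero form $C$ of the largest
degree $u\le k+1$ for which some class modulo $C$ has probability at least $q^{-(15/16)ru}$ under
$\mu$. Such a form exists, since $C=1$ qualifies. The density bound gives
$q^{-(15/16)ru}\le q^{rk/128}q^{-ru}$, that is, $u\le k/8$. By the maximality of $u$, the distribution
$\mu$ conditioned on the chosen class is $C$-regular. Remove this class and repeat. The process ends
because the support shrinks at each step.
\end{proof}

For a reflection $\sigma$, let $W_\sigma=\{P\in V_{2k}:P\circ\sigma=P\}$. In coordinates that
diagonalize $\sigma$, this space is spanned by the monomials of even degree in the second variable.
Hence $W_\sigma$ has codimension $k$. The following estimate is the heart of the lower bound.

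\begin{lemma}\label{lem:equidistribution}
Let $A$ and $B$ be independent, with a $C$-regular and an $E$-regular distribution respectively,
where $C$ and $E$ have degrees $u,v\le k/8$. Let $\sigma$ be a reflection such that $CE$ and
$(CE)\circ\sigma$ are coprime. Then
\[
\bigl|\,q^k\Prob[P_{A,B}\in W_\sigma]-1\,\bigr|\le\frac2q.
\]
\end{lemma}

\begin{proof}
Let $\omega=e^{2\pi\mathrm i/q}$. By the orthogonality of characters,
\[
q^k\Prob[P_{A,B}\in W_\sigma]-1=\sum_{\lambda}\Exp\omega^{\lambda(P_{A,B})},
\]
where $\lambda$ ranges over the nonzero functionals that vanish on $W_\sigma$. We will show that
\begin{equation}\label{eq:character}
\bigl|\Exp\omega^{\lambda(P_{A,B})}\bigr|\le q^{-rs/8}
\end{equation}
whenever such a $\lambda$ has order $s$. By Lemma~\ref{lem:apolar} and $r\ge32$, the sum is then at
most $\sum_{s\ge1}q^{3s-4s}\le2/q$ in absolute value.

Fix $\lambda$ of order $s$, with annihilating form $D$ of degree $s$. By regularity, we can write
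$A_i=a_i+CA_i'$ and $B_i=b_i+EB_i'$, where the $a_i,b_i$ are fixed and $A'\in V_{k-u}^r$,
$B'\in V_{k-v}^r$ are random. Then $\lambda(P_{A,B})$ is the sum of a function of $A'$, a function of
$B'$, and $\sum_{i=1}^r\beta(A_i',B_i')$, where
\[
\beta(a,b)=\lambda(CE\,ab),\qquad a\in V_{k-u},\ b\in V_{k-v}.
\]
The first two summands contribute factors of modulus $1$, which can be absorbed into the functions in
Fact~\ref{fact:lindsey}. There are two cases.

\emph{Case 1: $s\le k/2$.} For every $P\in V_{2k}$ we have $P+P\circ\sigma\in W_\sigma$, so
$\lambda(P\circ\sigma)=-\lambda(P)$. Hence $D\circ\sigma$ also annihilates $\lambda$. By
Lemma~\ref{lem:apolar}, it is a scalar multiple of $D$. Let $G=\gcd(D,CE)$. Both $G$ and
$G\circ\sigma$ divide $D$, and they are coprime by the hypothesis on $\sigma$. Therefore
$\deg G\le s/2$.

If $a$ lies in the left kernel of $\beta$, then $CEa$ is an annihilating form of degree
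$k+v\le2k+1-s$. By Lemma~\ref{lem:apolar}, $D$ divides $CEa$, and so $D/G$ divides $a$. It follows
that $\beta$ has rank at least $\deg(D/G)\ge s/2$.

The value $\lambda(P_{A,B})$ depends only on the residues of the $A_i'$ and $B_i'$ modulo $D$. On each
side, these residues range over a space of size $q^{rs}$. By regularity, their densities are bounded
by $q^{rs/16}$, and thus have $2$-norm at most $q^{rs/32}$. Fact~\ref{fact:lindsey}, applied to a
bilinear form of rank at least $rs/2$, bounds the left-hand side of~\eqref{eq:character} by
$q^{rs/16-rs/4}$.

\emph{Case 2: $s>k/2$.} By Lemma~\ref{lem:apolar}, the left kernel of $(a,b)\mapsto\lambda(ab)$ on
$V_k\times V_k$ is contained in $DV_{k-s}$. This bilinear form thus has rank at least $s$. Since
$\beta$ is its restriction to subspaces of codimensions $u$ and $v$, the rank of $\beta$ is at least
$s-k/4\ge s/2$. A class modulo a form of degree $k+1$ is a single point, so regularity bounds the
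densities of $A'$ and $B'$ by $q^{r(k+1)/16}\le q^{rs/8}$. Fact~\ref{fact:lindsey} now bounds the
left-hand side of~\eqref{eq:character} by $q^{rs/8-rs/4}$.

In both cases, \eqref{eq:character} follows.
\end{proof}

\subsection{The planting}\label{sec:sym-planting}

\begin{theorem}\label{thm:sym-planting}
The function $\SYM_{q,k,r}$ has an $(I,H,\delta)$-planting with
\[
I=k\log q,\qquad H=\left(\frac{rk}{128}-1\right)\log q,\qquad\delta=\frac{k^2+4}{q}.
\]
\end{theorem}

\begin{proof}
Define $\rho(A,B)=q^k\Prob_\sigma[P_{A,B}\in W_\sigma]$, where $\sigma$ is a uniformly random
reflection. Then $0\le\rho\le2^I$, and $\rho$ vanishes on $0$-inputs. For uniformly random $A$ and
$B$, Lemma~\ref{lem:equidistribution} applies to every $\sigma$ with $C=E=1$. Hence
$\Exp\rho\le1+2/q$ and
\[
\Prob[\SYM_{q,k,r}(A,B)=1]\le(q^2+q)\left(1+\frac2q\right)q^{-k}\le\frac4q,
\]
where the last step uses $k\ge3$. This verifies (i) and (ii) in Definition~\ref{def:planting}.

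For~(iii), first let $A$ and $B$ be $C$-regular and $E$-regular, with $\deg C,\deg E\le k/8$. By
Lemma~\ref{lem:coprime}, the hypothesis of Lemma~\ref{lem:equidistribution} fails for at most a
$k^2/q$ fraction of the reflections. Thus $\Exp\rho(A,B)\ge1-(k^2+2)/q$. For general densities $f,g$
bounded by $2^H$, decompose both by Lemma~\ref{lem:regular}. As $\rho\ge0$, the two discarded portions
lower this bound by at most $2/q$.
\end{proof}

\section{Interleaved rotations}\label{sec:rotations}

Fix integers $d\ge6$ and $k\ge6$. Alice's input is $A=(A_1,\dots,A_k)\in\mathrm O(d)^k$, and Bob's
input is $B=(B_1,\dots,B_k)\in\mathrm O(d)^k$. Let $W=B_kA_k\cdots B_1A_1$, and let $e_1$ be the first
standard basis vector. We study the partial function
\[
\ROT_{d,k}(A,B)=\begin{cases}1&\text{if }\langle e_1,We_1\rangle^2\ge2/3,\\
0&\text{if }\langle e_1,We_1\rangle^2\le1/3,\\ *&\text{otherwise.}\end{cases}
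\]
The parties can apply their matrices in turn to a register that starts in the state $e_1$. Bob then
measures in the standard basis, and outputs $1$ if he observes $e_1$. Therefore
\begin{equation}\label{eq:rot-protocol}
Q_{1/3}(\ROT_{d,k})\le2k\lceil\log d\rceil.
\end{equation}

\subsection{Separating the two parties}

For a bounded density $f$ on $\mathrm O(d)^k$ and an integer $\ell\ge1$, define
\[
\tau_\ell(f)=\bigl\|\Exp_U\,f(U)\;\pi_\ell(U_1)\otimes\dots\otimes\pi_\ell(U_k)\bigr\|_\Fr .
\]

\begin{lemma}\label{lem:contraction}
For all bounded densities $f,g$ and all $\ell\ge1$,
\[
\bigl\|\Exp_{A,B}f(A)g(B)\,\pi_\ell(W)\bigr\|_\Fr\le\tau_\ell(f)\,\tau_\ell(g).
\]
\end{lemma}

\begin{proof}
Expand $\pi_\ell(W)$ as a product of $2k$ matrices. The $(i_{2k},i_0)$ entry of the expectation is
\[
\sum_{i_1,\dots,i_{2k-1}}
\Exp_B\Bigl[g(B)\prod_{t=1}^k\pi_\ell(B_t)_{i_{2t},i_{2t-1}}\Bigr]\cdot
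\Exp_A\Bigl[f(A)\prod_{t=1}^k\pi_\ell(A_t)_{i_{2t-1},i_{2t-2}}\Bigr].
\]
This exhibits the expectation as a product of two matrices with inner index $(i_1,\dots,i_{2k-1})$.
Their Frobenius norms are $\tau_\ell(g)$ and $\tau_\ell(f)$, and this norm is submultiplicative.
\end{proof}

\subsection{Fourier coefficients of a bounded density}

We bound $\tau_\ell$ in two ways, one suited to high degrees and the other to low degrees.

\begin{lemma}\label{lem:level}
Let $f$ be a density on $\mathrm O(d)^k$ bounded by $2^H$. Then for all $\ell\ge1$ and $p\ge2$,
\begin{align}
\tau_\ell(f)&\le2^{H/2}N_\ell^{-k/2},\label{eq:high}\\
\tau_\ell(f)&\le2^{H/p}\left(\frac{3p\ell}{d}\right)^{k\ell/2}.\label{eq:low}
\end{align}
\end{lemma}

\begin{proof}
The entries of $N_\ell^{k/2}\pi_\ell(U_1)\otimes\dots\otimes\pi_\ell(U_k)$ are orthonormal functions of
$U$. Bessel's inequality and $\|f\|_2^2\le2^H$ give~\eqref{eq:high}.

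For~\eqref{eq:low}, realize $\Hcal_\ell$ as the space of symmetric traceless tensors, and let $\Pi$ be
the orthogonal projection of $(\RR^d)^{\otimes\ell}$ onto it. For a $d\times d$ matrix $X$, let
$\Gamma(X)$ be the restriction of $\Pi X^{\otimes\ell}$ to $\Hcal_\ell$. Take $X$ with independent
standard Gaussian entries. Its polar decomposition is $X=UP$, where $P=(X^\intercal X)^{1/2}$ and $U$
is uniform in $\mathrm O(d)$ and independent of $P$. We need two properties of $\Gamma(X)$.

\emph{The conditional expectation.} The law of $P$ is invariant under orthogonal conjugation. Hence
$\Exp\Gamma(P)$ commutes with $\pi_\ell$, and is a scalar $c_\ell$ by Schur's lemma. Since
$U^{\otimes\ell}$ commutes with $\Pi$,
\begin{equation}\label{eq:coupling}
\Exp[\Gamma(X)\mid U]=c_\ell\,\pi_\ell(U).
\end{equation}
To estimate $c_\ell$, let $z=(e_1+\mathrm ie_2)/\sqrt2$. As $z^\intercal z=0$, the tensor
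$z^{\otimes\ell}$ is a unit vector in the complexification of $\Hcal_\ell$. By Jensen's inequality,
\[
c_\ell=\Exp\,(z^*Pz)^\ell=\Exp\left(\frac{P_{11}+P_{22}}2\right)^\ell\ge\left(\frac{\Exp\tr P}{d}\right)^\ell.
\]
We have $\Exp\tr P^2=d^2$ and $\Exp\tr P^4=d^2(2d+1)\le3d^3$. H\"older's inequality gives
$(\Exp\tr P^2)^3\le(\Exp\tr P)^2\,\Exp\tr P^4$, so that $(\Exp\tr P)^2\ge d^3/3$. Thus
\begin{equation}\label{eq:c-ell}
c_\ell\ge(d/3)^{\ell/2}.
\end{equation}

\emph{The second moment.} For $M\in\Hcal_\ell\otimes\Hcal_\ell$,
\[
\langle M,\Gamma(X)\rangle=\sum M_{i_1\dots i_\ell;\,j_1\dots j_\ell}\,X_{i_1j_1}\cdots X_{i_\ell j_\ell}.
\]
Expand the expected square by Wick's formula. A pairing that joins two factors of the same copy takes
a trace of $M$, and contributes zero. Each of the remaining $\ell!$ pairings contributes
$\|M\|_\Fr^2$, by the symmetry of $M$. Hence
\begin{equation}\label{eq:wick}
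\Exp\langle M,\Gamma(X)\rangle^2=\ell!\,\|M\|_\Fr^2.
\end{equation}
In other words, the entries of $\Gamma(X)/\sqrt{\ell!}$ in an orthonormal basis are orthonormal random
variables.

Now take $k$ independent copies $X_t=U_tP_t$. For a tensor
$M\in(\Hcal_\ell\otimes\Hcal_\ell)^{\otimes k}$ with $\|M\|_\Fr=1$, put
\[
\Phi=\langle M,\pi_\ell(U_1)\otimes\dots\otimes\pi_\ell(U_k)\rangle,\qquad
\Psi=\langle M,\Gamma(X_1)\otimes\dots\otimes\Gamma(X_k)\rangle.
\]
By~\eqref{eq:coupling}, $\Phi=c_\ell^{-k}\Exp[\Psi\mid U_1,\dots,U_k]$. By~\eqref{eq:wick} and
independence, $\|\Psi\|_2=(\ell!)^{k/2}$. Moreover, $\Psi$ is a polynomial of degree $k\ell$ in
independent Gaussians. Therefore
\begin{align*}
\Exp[f\Phi]&\le2^{H/p}\,\|\Phi\|_p\\
&\le2^{H/p}\,c_\ell^{-k}\,\|\Psi\|_p\\
&\le2^{H/p}\,(3/d)^{k\ell/2}\,p^{k\ell/2}\,(\ell!)^{k/2}.
\end{align*}
Here the first step is H\"older's inequality together with
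$\|f\|_{p/(p-1)}\le\|f\|_\infty^{1/p}$; the second holds because conditional expectation is a
contraction; and the third uses~\eqref{eq:c-ell} and Fact~\ref{fact:hyper}. Since $\ell!\le\ell^\ell$
and $\tau_\ell(f)$ is the maximum of $\Exp[f\Phi]$ over $M$, this proves~\eqref{eq:low}.
\end{proof}

\subsection{The planting}

\begin{theorem}\label{thm:rot-planting}
The function $\ROT_{d,k}$ has an $(I,H,\delta)$-planting with
\[
I=4d,\qquad H=\frac{k\,d^{1-2/k}}{12},\qquad\delta=\frac3d.
\]
\end{theorem}

\begin{proof}
Let $\phi$ be the density of the uniform distribution on the cap
$\{\theta\in S^{d-1}:\|\theta-e_1\|\le1/4\}$. The sphere is covered by $9^d$ caps of this radius, so
$\phi\le9^d\le2^I$. Define
\[
\rho(A,B)=\Exp_{\theta\in S^{d-1}}[\phi(\theta)\,\phi(W\theta)].
\]
Then $0\le\rho\le2^I$. If $\rho(A,B)>0$, then $W$ maps some point of the cap into the cap. In that
case $\|We_1-e_1\|\le1/2$, so $\langle e_1,We_1\rangle\ge7/8$ and $(A,B)$ is a $1$-input. For uniformly
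random inputs, $W$ is uniform in $\mathrm O(d)$. Hence $\Exp\rho=1$ and
$\Exp\langle e_1,We_1\rangle^2=1/d$, and Markov's inequality gives $\Prob[\ROT_{d,k}\ne0]\le3/d$. This
verifies (i) and (ii) in Definition~\ref{def:planting}.

For~(iii), let $f,g$ be densities bounded by $2^H$. Expanding $\phi$ in spherical harmonics gives the
uniformly convergent series $\rho=1+\sum_{\ell\ge1}\langle\phi_\ell,\pi_\ell(W)\phi_\ell\rangle$. By
Lemma~\ref{lem:contraction} and~\eqref{eq:projection},
\begin{equation}\label{eq:series}
\bigl|\Exp[f(A)g(B)\rho(A,B)]-1\bigr|\le\sum_{\ell\ge1}N_\ell\,\tau_\ell(f)\,\tau_\ell(g).
\end{equation}
Put $\gamma=d^{-2/k}/12$, so that $H=\gamma dk$. We split the sum at $\gamma d$.

For $\ell\le\gamma d$, apply~\eqref{eq:low} with $p=2\gamma d/\ell\ge2$. This gives
$\tau_\ell(f)\tau_\ell(g)\le(12\gamma)^{k\ell}=d^{-2\ell}$. By~\eqref{eq:dimension}, the $\ell$-th term
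of~\eqref{eq:series} is at most $d^{-\ell}$.

For $\ell>\gamma d$, we claim that $N_\ell\ge4^{\gamma d}$. If $\gamma d<1$, this follows from
$N_\ell\ge d-1$. Otherwise, $m=\lceil\gamma d\rceil$ satisfies $m\le\ell$ and $m\le2\gamma d\le d/6$,
whence
\[
N_\ell\ge\binom{d+m-2}{m}\ge\left(\frac{d-1}{m}\right)^m\ge4^{\gamma d}.
\]
Consequently $2^H\le N_\ell^{k/2}$. By~\eqref{eq:high} and $k\ge6$, the $\ell$-th term
of~\eqref{eq:series} is at most $N_\ell^{1-k/2}\le N_\ell^{-2}\le(d+\ell-2)^{-2}$.

In total, the right-hand side of~\eqref{eq:series} is at most $\frac1{d-1}+\frac1{d-2}\le\frac3d$.
\end{proof}

\section{Quantum versus classical communication}\label{sec:main}

It remains to apply Theorem~\ref{thm:MAIN-condensation} to the two plantings. Given a constant error
$\epsilon\in(0,1/2)$, put $\eta=(1-2\epsilon)/4$, so that $\epsilon=\frac12-2\eta$. In each proof, $n$
is sufficiently large and $F$ denotes the function on $\zoo^n\times\zoo^n$ produced by
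Theorem~\ref{thm:MAIN-condensation}.

\begin{proof}[Proof of Theorem~\ref{thm:MAIN-total}]
Choose a prime $q$ with $n^3\le q\le2n^3$, and let
\[
k=\left\lceil\frac{2^{15}\,n}{\eta\,r\log q}\right\rceil.
\]
Since $32\le r\le\sqrt n$, we have $3\le k\le n$. In Theorem~\ref{thm:sym-planting}, we therefore get
$\delta=O(1/n)\le\eta^2/16$, as well as
\[
H\ge\frac{256n}{\eta}-\log q\ge\frac{128n}{\eta},\qquad I\le\frac{2^{15}n}{\eta r}+\log q=O(n/r).
\]
Theorem~\ref{thm:MAIN-condensation} gives $R_\epsilon(F)\ge n-2I-\log n-O(1)=n-O(n/r)$. The function
$F$ is total because $\SYM_{q,k,r}$ is. By Proposition~\ref{prop:sym-protocol}, it has a two-message
quantum protocol of cost $O(r\log^2n)$.
\end{proof}

\noindent Corollary~\ref{cor:MAIN-total} follows by taking $r=\lfloor\min\{r(n),\sqrt n\}\rfloor$ and
recalling that $R_\epsilon(F)\le n+1$.

\begin{proof}[Proof of Theorem~\ref{thm:MAIN-partial}]
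Let
\[
d=\left\lceil\frac{n}{(\log n)^{1-\zeta}}\right\rceil,\qquad
k=\left\lceil\frac4\zeta\cdot\frac{\log n}{\log\log n}\right\rceil.
\]
Then $d^{-2/k}\ge n^{-2/k}\ge(\log n)^{-\zeta/2}$. In Theorem~\ref{thm:rot-planting}, we have
$\delta\le\eta^2/16$ and
\[
H\ge\frac{n\,(\log n)^{\zeta/2}}{3\zeta\log\log n}\ge\frac{128n}{\eta}.
\]
Theorem~\ref{thm:MAIN-condensation} gives $R_\epsilon(F)\ge n-8d-\log n-O(1)$, as required.
By~\eqref{eq:rot-protocol}, $Q_{1/3}(F)=O(\log^2n/\log\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MAIN-tradeoff}]
Take $\epsilon=1/3$, so that $\eta=1/12$, and let $d=\lfloor n/16\rfloor$. In
Theorem~\ref{thm:rot-planting}, we have $\delta\le\eta^2/16$, $I\le n/4$, and $H\ge d^{1-2/k}/2$.
Theorem~\ref{thm:MAIN-condensation} gives
\[
R_{1/3}(F)\ge\min\left\{\frac{d^{1-2/k}}{3072},\ \frac n2-\log n\right\}-O(1)=\Omega(n^{1-2/k}),
\]
uniformly in $k\ge6$. The quantum bound is~\eqref{eq:rot-protocol}.
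\end{proof}

\end{document}
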